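\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\def\M{\widetilde M}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\e{\varepsilon}
\def\vf{\varphi}
\def\SS{\mathcal S}
\def\BB{\mathcal B}
\def\ZZ{\mathcal Z}
\def\WW{\mathcal W}
\def\Sh{\mathrm{Sh}}
\def\vol{\mathrm{vol}}
\def\var{\mathrm{var}}

\begin{document}
\title[Pesin's formula for $C^2$ metrics]{Pesin's formula and absolute continuity for $C^2$ metrics of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geodesic flow of a negatively curved $C^2$ metric on a closed manifold is a $C^1$ Anosov flow, and its unstable Jacobian is a priori only continuous. We prove that the Liouville measure is nevertheless the only invariant probability measure that satisfies Pesin's entropy formula. We also prove that the stable holonomy between any two spheres or horospheres is absolutely continuous. Large deviation bounds from every base point and a zero-noise limit theorem follow.
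\end{abstract}
\maketitle

\section{Statement of the results}

Throughout, $M$ is a closed connected smooth manifold of dimension $m\ge2$, and $g$ is a Riemannian metric on $M$ with negative sectional curvature. We only assume that $g$ is of class $C^2$, which is the natural condition for the curvature to be continuous. The geodesic flow $\{\Phi_t\}$ on the unit tangent bundle $SM$ is then a $C^1$ Anosov flow, and it preserves the normalized Liouville measure $m_L$. The question we address is whether the Sinai--Ruelle--Bowen description of $m_L$ holds at this regularity.

Write $M=\M/\Gamma$, where $\M$ is the universal cover, and let $\partial\M$ be the boundary at infinity. For a unit vector $v$, let $c_v$ be the geodesic with $\dot c_v(0)=v$. Let $B(v)>0$ be the mean curvature at $c_v(0)$ of the horosphere centered at $c_v(-\infty)$. This is the rate at which the flow expands unstable volume. If $\mu$ is an invariant probability measure, its entropy satisfies Ruelle's inequality $h_\mu\le\int B\,d\mu$ (\cite{Rue}). We say that $\mu$ satisfies \emph{Pesin's formula} if
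\begin{equation}\label{pesin}
h_\mu=\int B\,d\mu .
\end{equation}

The \emph{visual measure} $\lambda_x$ is the rotation invariant probability measure on the unit sphere of the tangent space at $x$. By a \emph{front} we mean a sphere of radius $1$ or a horosphere in $\M$. We identify a front $\SS$ with the set of its outward unit normals, so that horospheres are the strong unstable leaves. Let $\lambda_\SS$ be the Riemannian measure of $\SS$, and let $\lambda^\infty_\SS$ be its image on $\partial\M$ under $v\mapsto c_v(+\infty)$. If $\SS$ is the unit sphere about $x$, then $\lambda_\SS$ and $(\Phi_1)_*\lambda_x$ differ by a density bounded away from $0$ and $\infty$.

When the curvature is H\"older continuous, so is $B$, and two classical facts hold. The measures $\lambda_\SS^\infty$ are all equivalent, by the absolute continuity theorem of Anosov and Sinai (\cite{Ano,AS}). The measure $m_L$ is the only solution of (\ref{pesin}), by the work of Sinai and of Bowen and Ruelle (\cite{Sin,BR}). The second fact is what allows one to recognize $m_L$ among the possible limits of an approximation procedure, as in \cite{CY,LS}.

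For $C^1$ systems both facts can fail. A $C^1$ Anosov diffeomorphism may have foliations that are not absolutely continuous (\cite{RY}). A $C^1$ expanding map preserving Lebesgue measure may be non-ergodic, and then several measures satisfy the entropy formula (\cite{Qua}). An invariant volume still satisfies the formula (\cite{ST}), but the known uniqueness theorems assume some control of the modulus of continuity of the Jacobian (see \cite{Bow74,JO}), or genericity (\cite{Qiu}). For what can go wrong with geodesic flows when the derivative of the curvature is not controlled, see \cite{BBB,DT}. To our knowledge, neither fact was known for $C^2$ metrics, in any dimension. We prove both.

\begin{theo}\label{main}
Let $g$ be a negatively curved $C^2$ metric on a closed connected manifold $M$.
\begin{itemize}
\item[i)] The Liouville measure $m_L$ is the unique invariant probability measure of the geodesic flow that satisfies Pesin's formula.
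\item[ii)] For every continuous $f:SM\to\R$ and $\eta>0$ there are $C,c>0$ such that, for every $x\in M$ and $T>0$,
\[
\lambda_x\Big\{v:\ \Big|\frac1T\int_0^Tf(\Phi_tv)\,dt-\int f\,dm_L\Big|>\eta\Big\}\le Ce^{-cT}.
\]
\end{itemize}
\end{theo}

\begin{theo}\label{ac}
Under the same hypothesis, $\lambda^\infty_\SS$ and $\lambda^\infty_{\SS'}$ are equivalent for any two fronts $\SS,\SS'$. Away from the centers of horospheres, their Radon--Nikodym derivative is locally in $L^p$ for every $p<\infty$.
\end{theo}

Theorem \ref{main} contains the ergodicity of $m_L$. Ergodicity says nothing about singular measures, and the main task is to exclude these as solutions of (\ref{pesin}). Likewise, Theorem \ref{ac} allows no exceptional set of fronts: the visual measures at \emph{any} two points define the same class on $\partial\M$, and the weak stable holonomy between \emph{any} two strong unstable leaves is absolutely continuous. Our proofs use the compactness of $M$ and the continuity of the curvature. We make no claim for $C^{1,1}$ metrics or for noncompact manifolds.

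As an application, let $X$ be the geodesic spray and $\Delta^u$ the Laplacian along the weak unstable leaves, each leaf being identified with $\M$. Ledrappier and Shu (\cite{LS}) proved the following statement for $C^\infty$ metrics, in the equivalent form obtained by the flip $v\mapsto-v$. Their proof uses Yomdin's theory, which needs infinitely many derivatives.

\begin{cor}\label{noise}
Under the same hypothesis, let $m_\e$ be a stationary probability measure of the leafwise diffusion generated by $X+\e^2\Delta^u$. Then $m_\e\to m_L$ as $\e\to0$.
\end{cor}

The feature of geodesic flows that we exploit is that the rough quantity, the curvature, lives on $M$, and that geodesics cross each point of $M$ in many directions. We regularize the curvature at scale $r$ and obtain a regularization $B_r$ of $B$. No rate is available for the uniform convergence $B_r\to B$. In the mean over an expanded front, however, the error is essentially a power of $r$ (Proposition \ref{average}). This is an instance of the velocity averaging phenomenon of Golse, Lions, Perthame and Sentis (\cite{GLPS}). It shows that the orbit segments on which $B$ is badly approximated have exponentially small total weight. We then prove that such a continuous potential has only one equilibrium state (Proposition \ref{criterion}). Conditions that give small pressure to the irregular orbits appear, in other forms, in \cite{GP,CT}.

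Section 2 collects the geometric estimates and defines $B_r$. Section 3 states the two propositions, derives the results above from them, and proves the uniqueness criterion. Section 4 is devoted to the averaging estimate.

\section{Riccati equation and visual measures}

Fix $0<a<b$ such that the sectional curvatures lie strictly between $-b^2$ and $-a^2$. Fix a point $o\in\M$ and a bounded Borel fundamental domain $\Omega\ni o$. Distances between unit vectors are measured with a smooth Riemannian metric on $TM$. The letter $C$ denotes constants, and $o(T)$ denotes nondecreasing functions of $T$ alone that are negligible compared with $T$. Both may change from line to line and may depend on the data fixed in the statement at hand.

Since the Christoffel symbols are $C^1$, the geodesic flow and the parallel transport along it are $C^1$ flows. The Jacobi equation and the comparison theorems hold as usual. Distance functions to points are $C^2$ away from those points, and Busemann functions are $C^2$; the argument of \cite{HI} only uses the convergence of Jacobi fields.

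Let $\mathsf R$ be the curvature tensor, with the sign for which $\mathsf R(w,v,w,v)=-\sec(v,w)|v\wedge w|^2$. Let $K(v)$ be the symmetric endomorphism of $v^\perp$ defined by $\mathsf R(\cdot,v,\cdot,v)$. Along each geodesic, the Riccati equation
\[
U'+U^2=K
\]
has a unique symmetric solution defined on $\R$ with $a\le U\le b$. It depends continuously on $v$, and $B=\operatorname{tr}U$. Suppose that $U_1,U_2\ge a$ solve Riccati equations with right-hand sides $K_1,K_2$. Then $Z=U_1-U_2$ satisfies $Z'=K_1-K_2-U_1Z-ZU_2$. For the Hilbert--Schmidt norm, this gives
\begin{equation}\label{energy}
(|Z|^2)'+4a|Z|^2\le2\langle Z,K_1-K_2\rangle ,
\end{equation}
and therefore, for $s\le t$,
\begin{equation}\label{stable}
|Z(t)|\le e^{-2a(t-s)}|Z(s)|+\frac1{2a}\sup_{[s,t]}|K_1-K_2| .
\end{equation}

For $F\in C(SM)$ and $x,y\in\M$, let $F(x,y)$ be the integral of $F$ along the oriented geodesic segment from $x$ to $y$. Let $P(F)=\sup_\mu(h_\mu+\int F\,d\mu)$ be the pressure. The flow is expansive, so entropy is upper semicontinuous and the supremum is attained. The maximizing measures are the \emph{equilibrium states} of $F$.

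Define $\Theta(x,y)$ by $d\vol(y)=\Theta(x,y)\,d\lambda_x(v)\,dt$, where $y=c_v(t)$. For a front $\SS$, define $\Theta_\SS(y)$ outside $\SS$ by $d\vol(y)=\Theta_\SS(y)\,d\lambda_\SS(v)\,dt$ in the same way. The \emph{shadow} $\Sh(x,y)$ is the set of unit vectors at $x$ whose forward ray meets the unit ball about $y$.

\begin{lem}\label{geom}
Fix $D>0$ and $F\in C(SM)$. Let $x,y\in\M$, with $T=d(x,y)\ge2$.
\begin{itemize}
\item[i)] Suppose $d(x,x')\le D$ and $d(y,y')\le D$. Let $v,v'$ be the initial vectors of $[x,y]$ and $[x',y']$. There is $s$ with $|s|\le C$ such that
\[
d(\Phi_tv,\Phi_{t+s}v')\le C\big(e^{-at}+e^{-a(T-t)}\big),\qquad0\le t\le T.
\]
If $y=y'$, one can take $s=d(x',y)-T$ and omit the second exponential. In all cases $|F(x,y)-F(x',y')|\le o(T)$.
\item[ii)] We have $\Theta(x,y)=\Theta(y,x)$ and $|\log\Theta(x,y)-B(x,y)|\le C$. For every front $\SS$, $v\in\SS$ and $t\ge0$, we have $|\log\Theta_\SS(c_v(t))-B(c_v(0),c_v(t))|\le C$.
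\item[iii)] The shadow $\Sh(x,y)$ has diameter at most $Ce^{-aT}$, and $\lambda_x(\Sh(x,y))\ge e^{-B(x,y)-o(T)}$.
\item[iv)] Uniformly in $x$, the sum of $e^{F(x,\gamma o)}$ over the $\gamma\in\Gamma$ with $|d(x,\gamma o)-T|\le D$ is at most $e^{TP(F)+o(T)}$.
\end{itemize}
\end{lem}

\begin{proof}
The distance estimates in i) and iii) follow by comparison with constant curvature $-a^2$. The last assertion of i) then follows from the uniform continuity of $F$.

The symmetry of $\Theta$ expresses the constancy of the Wronskian. The logarithmic derivatives of $\Theta$ and $\Theta_\SS$ along $c_v$ are traces of solutions of the Riccati equation. By (\ref{stable}), these solutions approach $U$ exponentially fast. This proves ii). For the lower bound in iii), compute the volume of the unit ball about $y$ in polar coordinates centered at $x$, and use i) and ii).

For iv), split the points $\gamma o$ into a bounded number of $(2D+2)$-separated sets. For each of these sets, the initial vectors of the segments $[x,\gamma o]$ project to a $(T,\epsilon)$-separated subset of $SM$, where $\epsilon>0$ depends only on $M$. The bound follows from the description of the pressure by separated sets.
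\end{proof}

We now regularize the curvature. Take finitely many smooth charts of $M$, each defined near the closed unit ball of $\R^m$. Take a smooth partition of unity $\{\chi_\alpha\}$ supported in the corresponding balls of radius $1/4$. Let $\zeta$ be an even smooth probability density supported in the unit ball, and put $\zeta_r=r^{-m}\zeta(\cdot/r)$. For $r<1/4$, set
\[
\mathsf R_r=\sum_\alpha(\chi_\alpha\mathsf R)*\zeta_r ,
\]
where each convolution is taken componentwise in its chart. The tensor $\mathsf R_r$ has the symmetries of $\mathsf R$ and has $C^1$ norm at most $C/r$. It converges uniformly to $\mathsf R$ as $r\to0$.

Define $K_r(v)$ from $\mathsf R_r$ as before. There is $r_0\in(0,1/4)$ such that $a^2\le K_r\le b^2$ for $r\le r_0$. Let $U_r$ be the solution of $U_r'+U_r^2=K_r$ \emph{along the geodesics of $g$} with $a\le U_r\le b$, and put $B_r=\operatorname{tr}U_r$.

\begin{lem}\label{modulus}
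As $r\to0$, $B_r\to B$ uniformly. There is $A\ge1$ such that, for $r\le r_0$,
\[
d(v,w)\le r^A\quad\Longrightarrow\quad|B_r(v)-B_r(w)|\le Cr .
\]
\end{lem}

\begin{proof}
The first claim follows from (\ref{stable}). For the second, complete $v$ and $w$ to orthonormal frames at distance at most $Cr^A$, and transport these frames along the two geodesics. The frame flow is $C^1$, so at time $t$ they are at distance at most $Ce^{L|t|}r^A$ for some constant $L$. Let $T=(2a)^{-1}\log(1/r)$. On $[-T,0]$, the matrices of $K_r$ in the two frames differ by at most $Cr^{A-1-L/(2a)}$. Take $A=2+L/(2a)$ and apply (\ref{stable}) on $[-T,0]$.
\end{proof}

\section{Equilibrium states of a continuous potential}

Let $(\Sigma,\sigma)$ be a topologically mixing two-sided subshift of finite type. All words below are admissible. For $\vf\in C(\Sigma)$, write $S_n\vf=\sum_{i=0}^{n-1}\vf\circ\sigma^i$. For a word $w$ of length $n$, put
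\[
\vf(w)=\sup\{S_n\vf(z):\ z_0\cdots z_{n-1}=w\}.
\]
We again write $P$ for the pressure. The results of Section 1 rest on the next two propositions.

\begin{prop}\label{criterion}
Let $\vf\in C(\Sigma)$ satisfy $P(\vf)=0$, and let $\delta>0$. For all large $j$, let $\vf_j$ be a function of the coordinates $x_{-j},\dots,x_j$, and suppose that $\vf_j\to\vf$ uniformly. Call a word $w$ of length $2j+3$ \emph{$j$-bad} if
\[
|\vf_{j+1}(x)-\vf_j(x)|>e^{-\delta j}\quad\text{whenever }x_{-j-1}\cdots x_{j+1}=w .
\]
Assume that, for all large $j$,
\begin{equation}\label{bad}
\sum_{w\ j\text{-bad}}e^{\vf(w)}\le e^{-\delta j}.
\end{equation}
Then $\vf$ has exactly one equilibrium state.
\end{prop}

\begin{prop}\label{average}
Fix $D>0$. For every front $\SS$, every Borel set $E\subset\SS$ of diameter at most $D$, every $k\ge1$ and every $r$ with $e^{-ak}\le r\le r_0$,
\[
\int_k^{k+1}\!\!\int_E|B-B_r|(\Phi_tv)\,d\lambda_\SS(v)\,dt\le e^{o(k)}r^{1/16}.
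\]
\end{prop}

We prove Proposition \ref{criterion} at the end of this section and Proposition \ref{average} in the next one. We first draw the consequences.

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\in C(SM)$. Polar coordinates and Lemma \ref{geom} i), ii) and iv) give, uniformly in $x$,
\begin{equation}\label{laplace}
\int e^{\int_0^Tf(\Phi_tv)\,dt}\,d\lambda_x(v)\le C\int_{T\le d(x,y)\le T+1}e^{(f-B)(x,y)}\,d\vol(y)\le e^{TP(f-B)+o(T)}.
\end{equation}
Taking $f=0$, we get $P(-B)\ge0$. By Ruelle's inequality, $P(-B)=0$. So the solutions of (\ref{pesin}) are exactly the equilibrium states of $-B$, and there is at least one. We show that there is only one, and then that it is $m_L$.

\smallskip
\emph{Coding.} We use Bowen's symbolic dynamics for transitive $C^1$ Anosov flows (\cite{Bow73}; see also \cite[Lemma 2.1]{BR}, \cite[Chapter 9]{PP} and \cite{CLT}). It provides a topologically mixing subshift of finite type $\Sigma$, a roof function $\tau:\Sigma\to[\tau_0,\tau_1]\subset(0,\infty)$, and a semiconjugacy from the suspension flow onto $(SM,\Phi_t)$ that is at most $N_0$-to-one for some $N_0$. Write $\pi x$ for the image of $(x,0)$. The maps $\tau$ and $\pi$ are H\"older continuous: there is $\alpha>0$ such that
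\begin{equation}\label{holder}
|\tau(x)-\tau(y)|+d(\pi x,\pi y)\le Ce^{-\alpha j}\quad\text{if }x_i=y_i\text{ for }|i|\le j .
\end{equation}
Put
\[
\vf(x)=-\int_0^{\tau(x)}B(\Phi_t\pi x)\,dt,\qquad\vf^r(x)=-\int_0^{\tau(x)}B_r(\Phi_t\pi x)\,dt .
\]
Invariant measures lift through the semiconjugacy, and finite-to-one factor maps preserve entropy. By Abramov's formula, $P(\vf)=0$, and every equilibrium state of $-B$ comes from an equilibrium state of $\vf$. It is therefore enough to check the hypotheses of Proposition \ref{criterion}.

Set
\[
c=\frac{\min(\alpha,a\tau_0)}{4A},\qquad r_j=e^{-cj},\qquad\delta=\frac c{40}.
\]
From now on $j$ is large. On each cylinder defined by the coordinates $|i|\le j$, let $\vf_j$ be the value of $\vf^{r_j}$ at some chosen point of that cylinder. By (\ref{holder}) and Lemma \ref{modulus}, $|\vf_j-\vf^{r_j}|\le Cr_j$. In particular, $\vf_j\to\vf$ uniformly. Moreover, if $x_{-j-1}\cdots x_{j+1}$ is $j$-bad, then
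\begin{equation}\label{badorbit}
\int_0^{\tau_1}|B_{r_{j+1}}-B_{r_j}|(\Phi_t\pi x)\,dt\ge e^{-\delta j}-Cr_j .
\end{equation}

\smallskip
\emph{The weight of the bad words.} Fix $p$ such that any two symbols can be joined by inserting a word of length $p$, and let $n=2j+3+p$. For each $j$-bad word $w$, choose $z_w\in\Sigma$ that begins with $w$ and satisfies $\sigma^nz_w=z_w$. Let $v_w$ be the lift of $\pi z_w$ with footpoint in $\Omega$. Let $\ell_w=S_n\tau(z_w)$, and let $\gamma_w\in\Gamma$ be the element with $\gamma_wv_w=\Phi_{\ell_w}v_w$.

The endpoints of $c_{v_w}([0,\ell_w])$ are within bounded distance of $o$ and $\gamma_wo$. Since $\vf$ is uniformly continuous, Lemma \ref{geom} i) and iii) give
\begin{equation}\label{weight}
e^{\vf(w)}\le e^{S_n\vf(z_w)+o(j)}\le e^{-B(o,\gamma_wo)+o(j)}\le e^{o(j)}\lambda_o\big(\Sh(o,\gamma_wo)\big).
\end{equation}

These shadows overlap at most $Cj^2$ times. Indeed, $d(o,\gamma_wo)\le Cj$, so a ray from $o$ passes within distance $1$ of at most $Cj$ distinct points $\gamma_wo$. Also, the element $\gamma_w$ determines the closed geodesic through $\pi z_w$. This closed geodesic is the image of at most $N_0$ orbits of the suspension, and each of those contains at most $n$ points $(z,0)$ with $\sigma^nz=z$. Hence at most $N_0n$ words share the same $\gamma_w$.

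Inequality (\ref{badorbit}) applies to $x=\sigma^{j+1}z_w$. The orbit of $v_w$ reaches $\pi x$ at the time $t_w=S_{j+1}\tau(z_w)$, and both $t_w$ and $\ell_w-t_w$ are at least $j\tau_0$. Let $v\in\Sh(o,\gamma_wo)$. By Lemma \ref{geom} i), there is $|s|\le C$ such that
\[
d(\Phi_{t+s}v,\Phi_tv_w)\le Ce^{-aj\tau_0}\le r_{j+1}^A\qquad\text{for }t_w\le t\le t_w+\tau_1 .
\]
Lemma \ref{modulus} and (\ref{badorbit}) now yield
\[
I_j(v):=\int_{j\tau_0/2}^{2j\tau_1}|B_{r_{j+1}}-B_{r_j}|(\Phi_tv)\,dt\ge e^{-\delta j}-Cr_j\ge\tfrac12e^{-\delta j}.
\]
On the other hand, apply Proposition \ref{average} to the unit sphere about $o$, with $r=r_j$ and $r=r_{j+1}$, on each unit interval of this time range. This is allowed because $c\le a\tau_0/4$. We get $\int I_j\,d\lambda_o\le e^{o(j)}e^{-cj/16}$. By (\ref{weight}), the overlap bound and Markov's inequality,
\[
\sum_{w\ j\text{-bad}}e^{\vf(w)}\le e^{o(j)}\lambda_o\big\{I_j\ge\tfrac12e^{-\delta j}\big\}\le e^{o(j)}e^{\delta j-cj/16}=e^{o(j)}e^{-3\delta j/2}.
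\]
This proves (\ref{bad}). Hence $-B$ has a unique equilibrium state $\mu_0$.

\smallskip
\emph{Identification of $\mu_0$.} This step is the usual passage from uniqueness to large deviations (cf. \cite{Kif}). For $s>0$, let $\mu_s$ be an equilibrium state of $sf-B$. Then
\[
\int f\,d\mu_0\le\frac{P(sf-B)}s\le\int f\,d\mu_s .
\]
By upper semicontinuity of entropy, every limit point of $\mu_s$ as $s\to0$ is an equilibrium state of $-B$. So $\mu_s\to\mu_0$, and
\begin{equation}\label{derivative}
\lim_{s\downarrow0}\frac{P(sf-B)}s=\int f\,d\mu_0 .
\end{equation}
Apply (\ref{laplace}) to $\pm sf$ with $s$ small, and use Chebyshev's inequality. This gives statement ii) with $\mu_0$ in place of $m_L$. Integrating over $x$, we see that the time averages of $f$ converge to $\int f\,d\mu_0$ in $m_L$-probability. They are bounded, and their $m_L$-mean is $\int f\,dm_L$. Therefore $\mu_0=m_L$.
\end{proof}

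\begin{proof}[Proof of Theorem \ref{ac}]
The measures have no atoms, so the centers of horospheres are negligible. Let $E\subset\SS$ be a compact set whose image at infinity avoids the center of $\SS'$, if $\SS'$ is a horosphere. Let $\lambda_E^\infty$ be the image of $\lambda_\SS|_E$ at infinity. It suffices to show that $\lambda_E^\infty$ has a density in $L^p(\lambda_{\SS'}^\infty)$ for each $1<p<\infty$.

The nearest point projection onto the ball or horoball bounded by $\SS'$ extends continuously to $\partial\M$, except at the center of the horoball. So there is a compact set $E'\subset\SS'$ such that, for $v\in E$ and $t$ large, the point $y=c_v(t)$ is also of the form $c_{v'}(t')$ with $v'\in E'$. By Lemma \ref{geom} i), there is $D$ such that $s=t'-t$ satisfies $|s|\le D$, and
\begin{equation}\label{close}
d(\Phi_uv,\Phi_{u+s}v')\le Ce^{-au},\qquad0\le u\le t .
\end{equation}

Put $c=a/(2A)$ and $r_k=e^{-ck}$. For a unit vector $w$ and large $N$, let
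\[
G_N(w)=\sum_{k\ge N}\int_{k-D}^{k+1+D}|B-B_{r_k}|(\Phi_uw)\,du .
\]
By Proposition \ref{average}, with $\beta=c/20$ and $N$ large,
\begin{equation}\label{tail}
\int_EG_N\,d\lambda_\SS+\int_{E'}G_N\,d\lambda_{\SS'}\le e^{-\beta N}.
\end{equation}
Let $\Psi(y)=\log\Theta_{\SS'}(y)-\log\Theta_\SS(y)$. By Lemma \ref{geom} ii), it equals $\int_0^t\big(B(\Phi_{u+s}v')-B(\Phi_uv)\big)\,du$ up to a bounded error. The times $u\le N$ contribute at most $o(N)$, by (\ref{close}) and uniform continuity. On $[k,k+1]$ with $k\ge N$, insert $B_{r_k}$ and use (\ref{close}) and Lemma \ref{modulus}. We obtain, for all large $N$ and independently of $t$,
\begin{equation}\label{psi}
|\Psi(y)|\le o(N)+G_N(v)+G_N(v').
\end{equation}

For $T$ large, let $\nu_T$ be the image of $\lambda_\SS\times dt$ on $E\times[T,T+1]$ under $(v,t)\mapsto c_v(t)$. Let $\nu_T'$ be the image of $\lambda_{\SS'}\times dt$ on $E'\times[T-D,T+1+D]$ under the same map. Then $\nu_T\ll\nu_T'$, with density $e^\Psi$ on the set that carries $\nu_T$.

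Given $q>0$, take $N=\lceil(2p+3)q/\beta\rceil$. If $q\ge q_0(p)$, the term $o(N)$ in (\ref{psi}) is at most $q-2$. Thus $\Psi>q$ forces $G_N(v)>1$ or $G_N(v')>1$. Where $\Psi\le2q$, we have $\nu_T\le e^{2q}\nu'_T$. So (\ref{tail}) gives
\[
\nu_T\{q<\Psi\le2q\}\le e^{-\beta N}+e^{2q}(2D+1)e^{-\beta N}\le Ce^{-(2p+1)q}.
\]
Summing over dyadic values of $q$, we find that $\int e^{(p-1)\Psi}d\nu_T$ is bounded independently of $T$. In other words, $d\nu_T/d\nu_T'$ is bounded in $L^p(\nu'_T)$. By H\"older's inequality, for continuous $h$ on $\M\cup\partial\M$,
\[
\int|h|\,d\nu_T\le C\Big(\int|h|^{p/(p-1)}d\nu'_T\Big)^{(p-1)/p}.
\]
As $T\to\infty$, $\nu_T$ converges to $\lambda_E^\infty$, and $\nu'_T$ converges to a measure bounded by $(2D+1)\lambda^\infty_{\SS'}$. The inequality passes to the limit, and the claim follows by duality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noise}]
Let $b_\xi$ be a Busemann function of $\xi\in\partial\M$, increasing away from $\xi$. On the corresponding leaf, the diffusion is $\nabla b_\xi(Y_t)$, where $Y_t$ has generator $\e^2\Delta+\nabla b_\xi$ on $\M$. We regard functions on $SM$ as functions on this leaf. Then $\Delta b_\xi=B$.

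Fix $f\in C(SM)$ and $T>0$, and put $F=f-B$. Let $\widehat Y_t$ be the diffusion with generator $\e^2\Delta-\nabla b_\xi$, and set
\[
Q_\e=\sum_{\gamma\in\Gamma}\ \sup_{\xi,\ z\in\gamma\Omega}\E_z\Big[e^{\int_0^TF(\widehat Y_t)dt};\ \widehat Y_T\in\Omega\Big].
\]
The adjoint of $\e^2\Delta+\nabla b_\xi+f$ is $\e^2\Delta-\nabla b_\xi+F$. The Feynman--Kac formula, followed by the Markov property at the multiples of $T$, gives
\[
\int_\Omega\E_y\Big[e^{\int_0^{nT}f(Y_t)dt}\Big]d\vol(y)=\int_{\M}\E_z\Big[e^{\int_0^{nT}F(\widehat Y_t)dt};\ \widehat Y_{nT}\in\Omega\Big]d\vol(z)\le\vol(\Omega)\,Q_\e^n .
\]
The same bound holds for every translate of $\Omega$. By the Borel--Cantelli lemma, for every $\xi$ and almost every starting point, the upper limit of the time averages of $f$ is almost surely at most $T^{-1}\log Q_\e$. The law of $Y_1$ is absolutely continuous, so this holds for every starting point. By stationarity, $\int f\,dm_\e\le T^{-1}\log Q_\e$.

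As $\e\to0$, $\widehat Y$ converges in probability on $[0,T]$ to the geodesic from $z$ towards $\xi$, uniformly in $z$ and $\xi$. Its displacement has Gaussian tails, uniformly for $\e\le1$, while $\Gamma$ has at most exponential growth. Dominated convergence and Lemma \ref{geom} i) and iv) give $\limsup_{\e\to0}Q_\e\le e^{TP(F)+o(T)}$. Letting $T\to\infty$, we get
\[
\limsup_{\e\to0}\int f\,dm_\e\le P(f-B).
\]
Replace $f$ by $\pm sf$ and conclude with (\ref{derivative}).
\end{proof}

\subsection{Proof of Proposition \ref{criterion}}
Equilibrium states exist because the shift is expansive. The plan is to replace $\vf$ by a potential $\psi$ whose distortion is $o(J)$, and for which the equilibrium states of $\vf$ are optimal up to an error exponentially small in $J$. Two distinct equilibrium states would then produce too many orbit segments of large weight.

Let $\BB_j=\{|\vf_{j+1}-\vf_j|>e^{-\delta j}\}$. For large $J$, put
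\[
\BB=\bigcup_{j\ge J}\BB_j,\qquad\psi=\vf_J+\sum_{j\ge J}(\vf_{j+1}-\vf_j)\mathbf 1_{\Sigma\setminus\BB_j},\qquad\kappa=\sum_{j\ge J}e^{-\delta j/2}.
\]
In this subsection, the constants $C$ do not depend on $J$. The function $\psi$ is continuous and equals $\vf$ outside $\BB$. The number $\epsilon=\|\psi-\vf\|_\infty$ tends to $0$ as $J\to\infty$, and $|P(\psi)|\le\epsilon$.

Let $\var_n$ denote the largest oscillation on a cylinder defined by the coordinates $|i|\le n$. We have $\var_n\psi\le\var_n\vf+2\epsilon$ for $n\le J$, and $\var_n\psi\le Ce^{-\delta n}$ for $n>J$. Since $\var_n\vf\to0$,
\begin{equation}\label{V}
V:=1+\sum_{n\ge0}\var_n\psi=o(J).
\end{equation}
On the sequences beginning with a given word of length $n$, the sum $S_n\psi$ varies by at most $2V$. Fix $p$ such that any two words $w,w'$ can be joined into a word $w*w'$ by inserting $p$ symbols. Then
\begin{equation}\label{glue}
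\psi(w*w')\ge\psi(w)+\psi(w')-CV .
\end{equation}
For a set $\WW$ of words, let $\ZZ(\WW)=\sum_{w\in\WW}e^{\psi(w)}$. Let $\ZZ_n$ be this sum over all words of length $n$, with $\ZZ_0=1$. Joining $i$ words of length $n$ gives $\ZZ_{i(n+p)-p}\ge(e^{-CV}\ZZ_n)^i$. Letting $i\to\infty$, we obtain as in \cite{Bow74}
\begin{equation}\label{upper}
\ZZ_n\le e^{CV+nP(\psi)}.
\end{equation}

\begin{lem}\label{peierls}
Let $t=\delta/20$. If $J$ is large, every invariant probability measure $\nu$ satisfies
\[
h_\nu+\int\psi\,d\nu+t\,\nu(\BB)\le P(\psi)+\kappa .
\]
\end{lem}

\begin{proof}
Fix $J'>J$, and let $\BB'=\bigcup_{J\le j<J'}\BB_j$. This set is open and closed. We bound the partition function $\ZZ_n'$ of the potential $\psi+t\mathbf 1_{\BB'}$.

Let $z\in\Sigma$. Each $i\in[J',n-J'-1]$ with $\sigma^iz\in\BB'$ is the center of an interval of length $2j+3$ in $[0,n-1]$ on which $z$ spells a $j$-bad word, for some $j\ge J$. By the Vitali covering lemma, there is a disjoint subfamily $\mathcal I$ of these intervals whose concentric triples cover all such $i$. Hence
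\[
S_n\mathbf 1_{\BB'}(z)\le2J'+3\sum_{I\in\mathcal I}|I| .
\]
Given $\mathcal I$, we sum separately over the words on its intervals and on the $\#\mathcal I+1$ gaps between them. On the intervals we use (\ref{bad}) and $\psi(w)\le\vf(w)+\epsilon|w|$. On the gaps we use (\ref{upper}). Writing $|I|=2j_I+3$ and recalling that $|P(\psi)|\le\epsilon$, we get
\[
\ZZ_n'\le e^{2tJ'+CV+nP(\psi)}\sum_{\mathcal I}\prod_{I\in\mathcal I}\exp\big(CV+(3t+2\epsilon)(2j_I+3)-\delta j_I\big).
\]
Since $j_I\ge J$ and $6t=3\delta/10$, (\ref{V}) shows that each factor is at most $e^{-\delta j_I/2}$ when $J$ is large. A family $\mathcal I$ is specified by saying, for each position, whether an interval starts there and what its length is. So the sum over $\mathcal I$ is at most $(1+\kappa)^n$. Thus $P(\psi+t\mathbf 1_{\BB'})\le P(\psi)+\kappa$. Apply the variational principle and let $J'\to\infty$.
\end{proof}

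Take $J$ so large that $\epsilon\le t/2$.

\begin{lem}\label{almost}
We have $P(\psi)\le\kappa$. Every equilibrium state $\mu$ of $\vf$ satisfies $h_\mu+\int\psi\,d\mu\ge-2\kappa$.
\end{lem}

\begin{proof}
Let $\nu$ be an equilibrium state of $\psi$. Lemma \ref{peierls} gives $t\nu(\BB)\le\kappa$. Since $|\psi-\vf|\le\epsilon\mathbf 1_\BB$, we have $P(\psi)\le P(\vf)+\epsilon\nu(\BB)\le\kappa$. Applying Lemma \ref{peierls} to $\mu$, we find
\[
-\epsilon\mu(\BB)\le h_\mu+\int\psi\,d\mu\le2\kappa-t\mu(\BB).
\]
Therefore $\epsilon\mu(\BB)\le(t-\epsilon)\mu(\BB)\le2\kappa$, and the left inequality gives the claim.
\end{proof}

Let $N=\lfloor1/\kappa\rfloor$, so that $\log N\ge\delta J/2-C$. For $n\le N$, (\ref{upper}) and Lemma \ref{almost} give $\ZZ_n\le e^{CV}$. Let $\mu$ be an equilibrium state of $\vf$, and let $\WW$ be a set of words of length $n\le N$ with total measure $\theta=\mu(\WW)\ge1/2$. Apply Jensen's inequality on $\WW$ and on its complement. This gives
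\[
-2\le n\Big(h_\mu+\int\psi\,d\mu\Big)\le\sum_{|w|=n}\mu[w]\big(\psi(w)-\log\mu[w]\big)\le\log2+\theta\log\ZZ(\WW)+(1-\theta)CV .
\]
Consequently,
\begin{equation}\label{lower}
\ZZ(\WW)\ge e^{-CV}.
\end{equation}

Suppose now that uniqueness fails. Ergodic components of an equilibrium state are equilibrium states, so there are two distinct ergodic ones, $\mu_1$ and $\mu_2$. Choose a word $u$ with $3\eta:=|\mu_1[u]-\mu_2[u]|>0$. Say that a word has \emph{type $i$} if the frequency of $u$ in it is within $\eta$ of $\mu_i[u]$. No word has both types.

Let $\WW_1(n)$ be the set of words of length $n$ all of whose suffixes of length at least $\ell$ have type $1$. Let $\WW_2(n)$ be the set of words of length $n$ all of whose prefixes of length at least $\ell$ have type $2$. By the ergodic theorem for $\sigma^{-1}$ and for $\sigma$, we can fix $\ell$, independently of $J$, so that $\mu_i(\WW_i(n))\ge1/2$ for all $n$ and $i=1,2$.

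For each multiple $n$ of $\ell+p$ with $0<n\le N-\ell-p$, consider the set of words of length $N$
\[
\mathcal C_n=\{w*w':\ w\in\WW_1(n),\ w'\in\WW_2(N-n-p)\}.
\]
By (\ref{glue}) and (\ref{lower}), $\ZZ(\mathcal C_n)\ge e^{-CV}$. These sets are pairwise disjoint. Indeed, if $n<n'$, the subword in positions $n+p,\dots,n'-1$ has length at least $\ell$. It has type $2$ for a word in $\mathcal C_n$ and type $1$ for a word in $\mathcal C_{n'}$. It follows that
\[
\Big(\frac N{\ell+p}-2\Big)e^{-CV}\le\ZZ_N\le e^{CV}.
\]
For large $J$, this contradicts (\ref{V}) and $\log N\ge\delta J/2-C$. Proposition \ref{criterion} is proved. \qed

\section{The proof of Proposition \ref{average}}

After time $k$, a piece of a front covers $M$ by many sheets, and each sheet carries a Lipschitz field of directions. We need an averaging lemma for such a finite family of fields. The division of frequencies according to their angle with the velocity is the one used in \cite{GLPS}.

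\begin{lem}\label{velocity}
Let $L,W>0$ and $0<\rho<1$. For $i$ in a finite set, let $V_i:\R^m\to\R^m$ be bounded by $L$ and $L$-Lipschitz. Let $H_i\in L^2(\R^m)$ and $w_i>0$ satisfy $\|H_i\|_2+\|V_i\cdot\nabla H_i\|_2\le w_i$. Assume that, for all $y\in\R^m$ and $\xi\in\R^m\setminus\{0\}$,
\begin{equation}\label{spread}
\sum_iw_i\le W,\qquad\sum_{i:\ |V_i(y)\cdot\xi|\le\rho|\xi|}w_i\le W\rho .
\end{equation}
Then $H=\sum_iH_i$ satisfies $\|H-H*\zeta_r\|_2\le CW\rho^{1/2}$ for $r\le\rho^4$, where $C$ depends only on $m$, $L$ and $\zeta$.
\end{lem}

\begin{proof}
Let $\Pi_\Lambda$, $\Lambda\in2^{\mathbb Z}$, be smooth Littlewood--Paley multipliers supported in $\{\Lambda/2\le|\xi|\le2\Lambda\}$, with $\sum_\Lambda\Pi_\Lambda^2=\mathrm{Id}$. Fix $\Lambda\ge1$ and put $h_i=\Pi_\Lambda H_i$, $h=\Pi_\Lambda H$. We have $\|h_i\|_2\le w_i$ and $\|\nabla h_i\|_2\le C\Lambda w_i$. By the Friedrichs commutator estimate, $[V_i\cdot\nabla,\Pi_\Lambda]$ is bounded on $L^2$ uniformly in $\Lambda$. So $\|V_i\cdot\nabla h_i\|_2\le Cw_i$.

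Tile $\R^m$ by cubes $Q$ of side $\Lambda^{-1/2}$ with centers $y_Q$. Choose smooth functions $\theta_Q$ supported in the doubled cubes, with $\sum_Q\theta_Q^2=1$ and $|\nabla\theta_Q|\le C\Lambda^{1/2}$. Put $f_{i,Q}=\theta_Qh_i$ and $f_Q=\theta_Qh$. From the identity
\[
V_i(y_Q)\cdot\nabla f_{i,Q}=\theta_QV_i\cdot\nabla h_i+\theta_Q(V_i(y_Q)-V_i)\cdot\nabla h_i+h_iV_i(y_Q)\cdot\nabla\theta_Q
\]
we obtain
\begin{equation}\label{frozen}
\sum_Q\|V_i(y_Q)\cdot\nabla f_{i,Q}\|_2^2\le C\Lambda w_i^2 .
\end{equation}

For $|\xi|>\Lambda/4$, separate the indices $i$ according to whether $|V_i(y_Q)\cdot\xi|\le\rho|\xi|$. By the Cauchy--Schwarz inequality and (\ref{spread}),
\[
|\widehat f_Q(\xi)|\le\Big(W\rho\sum_i\frac{|\widehat f_{i,Q}(\xi)|^2}{w_i}\Big)^{1/2}+\frac4{\rho\Lambda}\sum_i|V_i(y_Q)\cdot\xi|\,|\widehat f_{i,Q}(\xi)| .
\]
By (\ref{frozen}) and Minkowski's inequality, the last term has norm at most $CW\rho^{-1}\Lambda^{-1/2}$ in $L^2$ of the variables $(\xi,Q)$.

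For the remaining frequencies, let $\Pi'$ be a smooth multiplier at scale $\Lambda$, equal to $1$ for $|\xi|\le\Lambda/4$ and supported in $\{|\xi|<\Lambda/2\}$. Then $\Pi'h=0$, so $\Pi'f_Q=[\Pi',\theta_Q]h$. The map $y\mapsto(\theta_Q(y))_Q\in\ell^2$ is $C\Lambda^{1/2}$-Lipschitz. Young's inequality therefore gives $\sum_Q\|\Pi'f_Q\|_2^2\le C\Lambda^{-1}W^2$. Altogether,
\[
\|\Pi_\Lambda H\|_2^2=\sum_Q\|f_Q\|_2^2\le CW\rho\sum_i\frac{\|\Pi_\Lambda H_i\|_2^2}{w_i}+\frac{CW^2}{\rho^2\Lambda}.
\]

Sum over $\Lambda\ge\rho^{-3}$, using $\sum_\Lambda\|\Pi_\Lambda H_i\|_2^2\le w_i^2$. The part of $H$ with frequencies $|\xi|\ge2\rho^{-3}$ thus has norm at most $CW\rho^{1/2}$. For $|\xi|\le2\rho^{-3}$ and $r\le\rho^4$, we have $|1-\widehat\zeta(r\xi)|\le C\rho$. Since $\|H\|_2\le W$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{average}]
We may assume that $k$ is large, since for bounded $k$ the condition $r\ge e^{-ak}$ makes the statement trivial. Put $Z=U-U_r$, and
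\[
\mathcal E(t)=\int_E|Z|^2(\Phi_tv)\,d\lambda_\SS(v),\qquad\mathcal F(t)=\int_E\langle Z,K-K_r\rangle(\Phi_tv)\,d\lambda_\SS(v).
\]
We have $\lambda_\SS(E)\le C$ and $|B-B_r|\le C|Z|$. By the Cauchy--Schwarz inequality, it is enough to prove that
\begin{equation}\label{goal}
\int_k^{k+1}\mathcal E(t)\,dt\le e^{o(k)}r^{1/8}.
\end{equation}

\smallskip
\emph{Reduction to an integral over $M$.} By (\ref{energy}), $\mathcal E'+4a\mathcal E\le2\mathcal F$. Let $\chi$ be the Lipschitz function that vanishes outside $[k/2,k+2]$, equals $e^{2a(t-k-1)}$ on $[k/2+1,k+1]$, and is affine on the two remaining intervals. The function $4a\chi-\chi'$ is at least $-e^{-ak}$ on $[k/2,k/2+1]$, equals $2a\chi$ on $[k/2+1,k+1]$, and is nonnegative afterwards. Multiplying by $\chi$ and integrating by parts, we get
\begin{equation}\label{test}
\int_k^{k+1}\mathcal E\,dt\le C\Big|\int\chi\mathcal F\,dt\Big|+Ce^{-ak}.
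\end{equation}

Let $\beta$ be the distance to $\SS$, defined outside $\SS$, and let $V=\nabla\beta$. The Hessian of $\beta$ is bounded uniformly in $\SS$. Let $E^+=\{c_v(t):v\in E,\ t\ge0\}$. Changing variables,
\[
\int\chi\mathcal F\,dt=\int_{E^+}\frac{\chi(\beta)}{\Theta_\SS}\,(\mathsf R-\mathsf R_r)_{\mathsf{pqst}}\,Z^{\mathsf{ps}}(V)\,V^{\mathsf q}V^{\mathsf t}\,d\vol .
\]
Here $Z$ is extended by $0$ in the direction of $V$, and repeated indices are summed.

Insert the definition of $\mathsf R_r$, and treat one chart and one component at a time. Let $F$ be that component of $\chi_\alpha\mathsf R$. Let $\chi_0$ be a smooth cutoff equal to $1$ on the ball of radius $1/2$ and supported in the ball of radius $3/4$. Index by $i$ the lifts to $\M$ of the unit ball of the chart that meet $E^+\cap\{k/2\le\beta\le k+2\}$. Let $V_i$ be the field $V$ on the $i$-th lift, read in the chart. Let $H_i$ be the function
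\[
\chi_0\,\sqrt{\det g}\;\mathbf 1_{E^+}\,\chi(\beta)\,\Theta_\SS^{-1}\,Z^{\mathsf{ps}}(V)\,V^{\mathsf q}V^{\mathsf t}
\]
on that lift, read in the chart and extended by zero. With $H=\sum_iH_i$, the integral $\int\chi\mathcal F\,dt$ is a sum of a bounded number of terms of the form
\begin{equation}\label{pairing}
\int_{\R^m}(F-F*\zeta_r)\,H=\int_{\R^m}F\,(H-H*\zeta_r),
\end{equation}
where $\|F\|_2\le C$.

\smallskip
\emph{Regularity along the rays.} The fields $V_i$ are $C^1$ on the closed unit ball, with uniform bounds. Extend them by $V_i(y)=V_i(y/|y|)$ for $|y|>1$. Their integral curves in the ball are geodesics. Along these curves $\mathbf 1_{E^+}$ is constant, and $\log\Theta_\SS$ has the bounded derivative $\Delta\beta$. The tensor $Z$ and its covariant derivative along them are bounded, by the Riccati equations. The Christoffel symbols are bounded as well. Hence
\[
\|H_i\|_2+\|V_i\cdot\nabla H_i\|_2\le w_i:=C\sup\Theta_\SS^{-1},
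\]
where the supremum is taken over the $i$-th lift and the derivative is understood in the sense of distributions. No transverse regularity of $Z$ or $\Theta_\SS$ has been used.

\smallskip
\emph{Spreading of the directions.} We check (\ref{spread}) with $\rho=r^{1/4}$ and $W=e^{o(k)}$. It suffices to consider $y$ in the closed unit ball. Let $y_i$ be the copy of $y$ in the $i$-th lift, and let $x$ be the footpoint of a vector in $E$. The nearest point projection onto a convex set is $1$-Lipschitz, so the $i$-th lift projects to $\SS$ within bounded distance of $x$. Also $k/2-C\le d(x,y_i)\le k+C$. By Lemma \ref{geom} i) and ii), then the symmetry of $\Theta$, and then iii),
\[
w_i\le e^{-B(x,y_i)+o(k)}\le e^{-B(y_i,x)+o(k)}\le e^{o(k)}\lambda_{y_i}\big(\Sh(y_i,x)\big).
\]
Moreover, every vector of $\Sh(y_i,x)$ is within $Ce^{-ak/2}$ of $-V(y_i)$.

Project all these shadows to the unit sphere $S_yM$. They become the shadows, seen from one lift of $y$, of distinct points of $\Gamma x$ at distance at most $k+C$. So they overlap at most $Ck$ times, and $\sum_iw_i\le e^{o(k)}$.

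Now let $|\xi|=1$. Since $r\ge e^{-ak}$, we have $e^{-ak/2}\le\rho$. If $|V_i(y)\cdot\xi|\le\rho$, the $i$-th shadow therefore lies in the band $\{v\in S_yM:|v\cdot\xi|\le C\rho\}$. This band has $\lambda_y$-measure at most $C\rho$. Hence the corresponding $w_i$ add up to at most $e^{o(k)}\rho$, which proves (\ref{spread}).

\smallskip
Lemma \ref{velocity} now bounds (\ref{pairing}) by $e^{o(k)}r^{1/8}$. Together with (\ref{test}) and $e^{-ak}\le r$, this gives (\ref{goal}).
\end{proof}

\end{document}
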